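\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\Q{\mathbb Q}
\def\o{\omega}\def\e{\varepsilon}\def\pa{\partial}\def\vt{\vartheta}
\def\cD{\mathcal D}\def\cH{\mathcal H}\def\cK{\mathcal K}\def\cN{\mathcal N}
\def\cU{\mathcal U}\def\cW{\mathcal W}\def\cZ{\mathcal Z}\def\cC{\mathcal C}
\def\fa{\mathfrak a}\def\fm{\mathfrak m}
\def\sp#1{\langle #1\rangle}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}[Prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}{Remark}

\begin{document}

\title[Isolated elliptic points and Herman's conjecture]{Isolated elliptic fixed points and Herman's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

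\begin{abstract}
For every $d\ge3$ and every frequency vector, we construct a Hamiltonian on $\R^{2d}$, Gevrey of every order $\sigma>1$, with an elliptic equilibrium and no quasi-periodic torus of dimension $d$. We prove that analyticity rules this out for Diophantine frequencies: a Diophantine elliptic fixed point of a real analytic symplectic map or Hamiltonian flow is always accumulated by a positive measure set of invariant Lagrangian tori, as Herman conjectured. We also prove that the version of this conjecture for Diophantine invariant tori is false for $d\ge6$.
\end{abstract}

\maketitle

\section*{Introduction}

The origin is an elliptic equilibrium of frequency $\o_0\in\R^d$ for a Hamiltonian
\[
(*)\qquad H(z)=\sp{\o_0,r}+O(|z|^3),\qquad z=(x,y)\in\R^{2d},\quad r_j=\tfrac12(x_j^2+y_j^2).
\]
We call an invariant torus \emph{quasi-periodic} if its dynamics is conjugate to a minimal translation. The equilibrium is \emph{KAM-stable} if each of its neighborhoods contains a union of Lagrangian quasi-periodic tori of positive measure.

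KAM theory gives this property under a non-degeneracy condition on the Birkhoff normal form \cite{EFK1}. Herman \cite{H} conjectured that no such condition is needed at a Diophantine elliptic fixed point of an analytic symplectic map. The same conjecture is made for flows, near an equilibrium and near a Diophantine invariant torus \cite{EFK1,EFK2,FK2}. It holds for $d=2$ \cite{R}, even in the smooth category \cite{FK1}. For general $d$, Eliasson, Fayad and Krikorian proved that a Diophantine analytic torus is never isolated \cite{EFK2}, and that a Diophantine analytic equilibrium is accumulated by complex, not necessarily real, invariant tori \cite{EFK1}.

In the opposite direction, there are Gevrey tori that are not KAM-stable for $d\ge4$ \cite{EFK2}, and analytic ones with very Liouville frequencies \cite{FF}. For equilibria, Fayad and Saprykina \cite{FS} obtained $C^\infty$ Hamiltonians of any frequency without tori of dimension $d$ when $d\ge4$. Their examples for $d=3$ keep such tori on a sequence of hypersurfaces that accumulates the origin. Our first result removes these tori and improves the regularity. Put $\cZ=\{r_1\cdots r_d=0\}$.

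\begin{Main}\label{A}
Let $d\ge3$ and $\o_0\in\R^d$. There is a Hamiltonian $H$ on $\R^{2d}$ as in $(*)$, Gevrey of every order $\sigma>1$, such that $\cZ$ is foliated by invariant tori of dimension at most $d-1$, while every other orbit is bounded and accumulates on $\cZ$. In particular $H$ has no quasi-periodic torus of dimension $d$.
\end{Main}

For Diophantine $\o_0$ the bound $d\ge3$ is sharp by \cite{FK1}. The question left is whether one can take $\sigma=1$. Our main result is that one cannot. Let $R_{\o}$ be the time-$2\pi$ map of $\sp{\o,r}$.

\begin{Main}\label{B}
Let $d\ge1$.
\begin{enumerate}
\item Let $f$ be a germ of real analytic symplectic map of $(\R^{2d},0)$ with $Df(0)=R_{\o_0}$, where $\o_0$ is Diophantine mod $1$. Every neighborhood of $0$ contains a positive measure union of invariant analytic Lagrangian tori, on each of which $f$ is analytically conjugate to a Diophantine translation.
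\item The same holds for the flow of a real analytic $H$ as in $(*)$ with $\o_0$ Diophantine.
\end{enumerate}
\end{Main}

The proof uses the faces of the orthant of actions, which have no counterpart near an invariant torus. In fact the conclusion fails there.

\begin{Main}\label{C}
Let $d\ge6$ and $\o_0\in\R^d\setminus\{0\}$. There are a neighborhood of $\T^d\times\{0\}$ in $\T^d\times\R^d$ and a real analytic Hamiltonian $H(q,r)=\sp{\o_0,r}+O(|r|^2)$ on it, such that almost every orbit leaves this neighborhood. For $d\ge7$ one can take $H$ polynomial in $r$, with almost every orbit in $\{|r_d|<1\}$ unbounded.
\end{Main}

\begin{Rem}
Garay and van Straten have announced Theorem \ref{B}(2) in a stronger form, with density one under a Bruno condition, in the preprints \cite{G,GS1,GS2}. We know of no published version, and the conjecture is treated as open in \cite{FK2,FF}. Their approach is to show that the frequency map stays in the span of its Taylor series. In \cite{GS2} this rests on the assertion that a nonzero limit of holomorphic functions, none of which vanishes at a given point, does not vanish at that point. This fails for $x+1/n$. We do not use their results, and our argument allows flat deviations from that span.
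\end{Rem}

\begin{Rem}
We do not prove that the tori of Theorem \ref{B} have density one, and the conjecture for tori remains undecided for $d=3,4,5$. The examples of Theorem \ref{A} are Lyapunov stable, so they lack the diffusion obtained in \cite{FS} for indefinite $\o_0$.
\end{Rem}

Theorem \ref{A} uses the conjugation method \cite{AK} in Baire category form, like \cite{EFK2,FS}, but with a different integrable model. For Theorem \ref{B} we start from a counter-term theorem in the tradition of \cite{M,EFK1,EFK2}; expansions with coefficients meromorphic in the frequency also appear in \cite{GS1}. We then climb through families of lower dimensional tori of increasing dimension. These only involve Melnikov's small divisors. Along well chosen complex curves of frequencies, those divisors vanish only on the real axis, which makes the normal frequencies quasi-analytic. Curves of frequencies were used for elliptic tori by Eliasson \cite{E}, and quasi-analyticity in a complex frequency was proved for invariant circles in \cite{CMS}. Theorem \ref{C} exploits the opposite situation, where non-real resonances are dense. It combines series of the type introduced by Wolff \cite{W} with the multi-soliton construction of \cite{ZS}, and uses an action as a parameter as in \cite{EFK2,FF}.

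\section{Notations}

\noindent -- $\T=\R/2\pi\Z$, $|k|=\sum|k_j|$, and $\sp{\cdot,\cdot}$ is bilinear. For $\lambda\in\C$, $\|\lambda\|$ is the distance from $\lambda$ to $\Z$. The Poisson bracket is normalized by $\dot f=\{f,H\}$.

\noindent -- A vector $\o\in\R^d$ is \emph{Diophantine} if $|\sp{k,\o}|\ge\gamma|k|^{-\tau}$ for some $\gamma,\tau>0$ and all $k\in\Z^d\setminus\{0\}$. It is \emph{Diophantine mod $1$} if $(\o,1)$ is Diophantine.

\noindent -- For $J\subset\{1,\dots,d\}$, $J^c$ is the complement, $\o_J=(\o_j)_{j\in J}$, and $\C^J\subset\C^d$ is the coordinate subspace.

\noindent -- A smooth function is \emph{flat} at a point if its Taylor series there is zero.

\noindent -- $C$ denotes large constants that may change from line to line.

\section{Proof for Gevrey Hamiltonians}

Let $\mathcal G$ be the Fr\'echet space defined by the seminorms
\[
\sup_{|z|\le j}\ \sup_\alpha\ |\pa^\alpha f(z)|/\alpha!^{1+1/j},\qquad j\ge1.
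\]
It consists of the functions that are locally Gevrey of every order $\sigma>1$. This regularity admits cut-off functions, and is preserved by composition and by taking flows of compactly supported vector fields \cite{K}. All functions in this section have this regularity.

Fix $g$ with $g(t)=0$ for $t\le1$ and $g(t)=t$ for $t\ge2$. For $n\in\Z$ let $u_n=(1,\dots,1)+e_j$, where $j\equiv n$ mod $d$, and let $\ell_n=\sp{u_n,r}$. Any $d$ consecutive $u_n$ form a basis, and $\ell_m\le2\ell_n$ for all $m,n$. With $\Lambda=30$ and a finitely supported real sequence $\e$, put
\[
N_\e(r)=\sp{\o_0,r}+\sum_n\e_n\Lambda^ng(\Lambda^{-n}\ell_n).
\]
Consider the following subsets of $\R^{2d}$:
\[
O_n=\{4\Lambda^{n-1}<\ell_n<\tfrac12\Lambda^{n+1}\},\qquad
B_n=\{\ell_n\le\tfrac13\Lambda^{n+1}\},
\]
and $S_n=B_n\cap\{\ell_n\ge5\Lambda^{n-1}\}$. Then $B_n\subset B_{n-1}\cup S_n$, and $O_m\subset B_n$ for $m<n$. On $O_n$ we have $\ell_m>2\Lambda^m$ for $m<n$ and $\ell_m<\Lambda^m$ for $m>n$. Hence on $O_n$
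\begin{equation}\label{model}
N_\e=\sp{\varpi_n,r}+\e_n\Lambda^ng(\Lambda^{-n}\ell_n),\qquad \varpi_n=\o_0+\sum_{m<n}\e_mu_m.
\end{equation}
Consider the symplectic diffeomorphisms that, for some $n$, are compactly supported in $O_n\setminus\cZ$ and preserve $\ell_n$. Let $\cH$ be the set of all $N_\e\circ V^{-1}$ with $V$ in the group they generate.

\begin{Prop}\label{dense}
For every compact $\cC\subset\R^{2d}\setminus\cZ$, the Hamiltonians with no forward orbit contained in $\cC$ are dense in $\cH$.
\end{Prop}

\begin{proof}[Proof that Proposition \ref{dense} implies Theorem \ref{A}]
For $H\in\cH$, the function $H-\sp{\o_0,r}$ is flat at $0$, all $\{r_j,H\}$ vanish on $\cZ$, and $\{\ell_n,H\}=0$ on $\{\Lambda^n<\ell_n<2\Lambda^n\}$. These properties pass to the closure $\overline\cH\subset\mathcal G$. They give $(*)$, the foliation of $\cZ$, and boundedness of orbits.

By compactness, having no forward orbit in $\cC$ is an open condition. Baire's theorem gives $H\in\overline\cH$ that satisfies it for an exhausting sequence of sets $\cC$. Every orbit of $H$ then accumulates on $\cZ$. So every compact minimal set lies in one of the tori that foliate $\cZ$.
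\end{proof}

\begin{proof}[Proof of Proposition \ref{dense}]
Say that a pair $(\e,V)$ has property $P_n$ if no forward orbit of $N_\e\circ V^{-1}$ starting in $V(B_n)$ stays in $\cC$. A given pair has $P_n$ for $n$ very negative. Fix $n_+$ with $\cC\subset V(B_{n_+})$. We pass from $P_{n-1}$ to $P_n$ by changing $\e$ and replacing $V$ with $VU$, where $U$ is supported in $O_n$ and preserves $\ell_n$. The Hamiltonian will change arbitrarily little. For $n\le n_+$ such a $U$ preserves $B_{n_+}$, so finitely many steps prove the proposition.

The orbits starting in the compact set $V(B_{n-1})$ still leave $\cC$ after a small perturbation. Change $\e_{n-1},\dots,\e_{n-d}$ slightly so that $\varpi_n\in\Q^d$. As $d\ge3$, some $k\in\Z^d\setminus\{0\}$ is orthogonal to $\varpi_n$ and $u_n$. Take a compact convex $Q\subset(0,\infty)^d$ with $V^{-1}(\cC)\subset\{r\in Q\}$. Let $\chi(r)\ge0$ be compactly supported in $O_n\setminus\cZ$ and equal to $1$ on $S_n\cap\{r\in Q\}$. Let $U$ be the time-$T$ map of $\chi(r)\sin\sp{k,\theta}$, where $\theta$ denotes the angles conjugate to $r$. By \eqref{model}, $U$ preserves $N_\e$ and $\ell_n$.

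The sets $\sp{k,\theta}=0$ and $\sp{k,\theta}=\pi$ are invariant under this flow. On them $\dot r=-\chi k$ and $\dot r=\chi k$ respectively. Take $T$ large and $r$ in $S_n\setminus\cZ$. Then $U$ sends at least one of these two subsets of $\{r\}\times\T^d$ outside $\{r\in Q\}$. Indeed, if $r\in Q$ the point exits $Q$ and cannot return, by convexity. If $r\notin Q$, one of the two half-lines misses $Q$.

Now change $\e$ slightly to $\e'$, so that $\sp{k,\varpi_n'}\ne0$. Every orbit of $N_{\e'}$ in $S_n\setminus\cZ$ visits both values of $\sp{k,\theta}$. So the orbits of $N_{\e'}\circ(VU)^{-1}$ starting in $VU(S_n)=V(S_n)$ leave $\cC$. This Hamiltonian tends to $N_\e\circ V^{-1}$ as $\e'\to\e$. Since $VU(B_n)\subset V(B_{n-1})\cup V(S_n)$, property $P_n$ holds.
\end{proof}

\section{Invariant tori near an analytic fixed point}

\subsection{The frequency map}
Both parts of Theorem \ref{B} reduce to a Hamiltonian
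\[
H(t,z)=\sp{\o_0,r}+P(t,z),\qquad P=O(|z|^3),
\]
where $\o_0$ is Diophantine mod $1$, and $P$ is real, continuous in $t\in\T$ and holomorphic in a fixed ball.

For (2), multiply $H$ by a constant $\lambda$; for almost every $\lambda$ the vector $\lambda\o_0$ is Diophantine mod $1$. For (1), write $f=R_{\o_0}\circ g$. The isotopy $g_s(z)=g(sz)/s$ from the identity to $g$ is generated by analytic Hamiltonians of order $3$. Let $s(t)$ go smoothly from $0$ to $1$ on $[0,2\pi]$ and be constant near the endpoints. The composition of $g_{s(t)}$ with the flow of $\sp{\o_0,r}$ is generated by an $H$ as above, whose time-$2\pi$ map is $f$.

Put $\vt_k=\kappa e^{-\sqrt{|k|}}$, with $\kappa\le\frac14$ so small that $\|\sp{k,\o_0}\|>\vt_k$ for all $k\neq0$. Let
\[
\cK_J=\{k\in\Z^d\setminus\{0\}:\ |k_{J^c}|\le2\}.
\]
Call $\o\in\C^d$ \emph{$J$-good} if $\|\sp{k,\o}\|>\vt_k$ for all $k\in\cK_J$, and \emph{good} if this holds for all $k\ne0$. Let $\cD$ be the set of real good vectors that are Diophantine mod $1$.

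\begin{Prop}\label{freq}
There are a $C^\infty$ map $c\mapsto\o(c)\in\C^d$, defined near $0\in\C^d$, real for real $c$, with $\o(0)=\o_0$, and a smooth local diffeomorphism $\Psi$ of $(\R^{2d},0)$, with the following properties.
\begin{enumerate}
\item If $c\in\C^J$ and $\o(c)$ is $J$-good, the differential of $\o|_{\C^J}$ at $c$ is $\C$-linear.
\item If $\o(c)$ is good, the Taylor series of $\o$ at $c$ does not involve the conjugate variables, and the formal form $\sum\o_jdc_j$ is closed.
\item Let $c^*$ be real, $\o^*=\o(c^*)$ good, and $\pa\o_J/\pa c_J(c^*)$ invertible. If the restriction of $\o-\o^*$ to $\{c\in\R^d:\o_J(c)=\o_J^*\}$ is flat at $c^*$, then this restriction vanishes near $c^*$.
\item If $c\in(0,\infty)^d$ and $\o(c)$ is good, $\Psi(\{r=c\})$ is an analytic Lagrangian torus, invariant under the time-$2\pi$ map, with dynamics analytically conjugate to $R_{\o(c)}$. If $H$ is autonomous, the same holds for the flow.
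\end{enumerate}
\end{Prop}

The next statement, proved in Section \ref{scurve}, is the source of Diophantine frequencies. It has no hypothesis of Rüssmann type, and $h$ may be constant up to a flat function.

\begin{Prop}\label{curve}
Let $\o^*\in\cD$, $J\subset\{1,\dots,d\}$, $v\in\Z^J$, $a\in\Z$, and let $q\ge1$ be an integer. Let $h$ be a $C^\infty$ map from a neighborhood of $0\in\C$ to $\C^{J^c}$, real on the real axis, and put
\[
F(\zeta)=(1+a\zeta^q)\o^*+\zeta^q(v,h(\zeta)).
\]
Assume that
\begin{enumerate}
\item $\sp{l,h(0)}\notin\Z$ for all $l\in\Z^{J^c}$ with $0<|l|\le2$;
\item $\bar\pa F(\zeta)=0$ whenever $\zeta\ne0$ and $F(\zeta)$ is $J$-good.
\end{enumerate}
Then $\Leb\{x\in[0,\delta]:F(x)\notin\cD\}=O(\delta^2)$ as $\delta\to0$.
\end{Prop}

\subsection{Climbing the faces}
Call $c^*\in\R^d$ \emph{admissible of type $J$} if
\[
c^*_j>0\ \text{ for } j\in J,\qquad c^*_{J^c}=0,\qquad \o(c^*)\in\cD,\qquad \det\frac{\pa\o_J}{\pa c_J}(c^*)\ne0.
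\]
The origin is admissible of type $\emptyset$. Near an admissible point, with $\o^*=\o(c^*)$, the functions $\nu=\o_J(c)-\o^*_J$ and $\lambda=c_{J^c}$ are smooth coordinates on $\C^d$. Write $\Omega(\nu,\lambda)=\o_{J^c}(c)$ and $\Omega^*=\o^*_{J^c}$. By Proposition \ref{freq}(2), the Taylor series of $\Omega$ is a series in $(\nu,\lambda)$, and $\sum\Omega_jd\lambda_j$ is formally closed on $\{\nu=0\}$. So this series has the form
\begin{equation}\label{taylor}
\Omega^*+B\nu+\nabla G(\lambda)+(\text{terms of degree}\ge2\text{ containing some }\nu_j),
\end{equation}
where $G$ is a real formal series of order at least $2$. Call $c^*$ \emph{rigid} if $G=0$.

\begin{Lem}\label{climb}
Let $c^*$ be admissible of type $J$.
\begin{enumerate}
\item[(a)] In any neighborhood of $c^*$ in $\R^J$, the admissible points of type $J$ have positive $|J|$-dimensional measure.
\item[(b)] If $c^*$ is not rigid, it is a limit of admissible points whose type strictly contains $J$.
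\end{enumerate}
\end{Lem}

\begin{proof}[Proof of Theorem \ref{B}]
Fix an arbitrarily small open ball around $0\in\R^d$. Among its admissible points choose one, $c^*$, whose type $J$ has maximal cardinality. By (b), all admissible points of type $J$ in the ball are rigid.

In the coordinates attached to $c^*$, (a) gives a positive measure set of $\nu$ for which $(\nu,0)$ is admissible. For each of them, rigidity and Proposition \ref{freq}(3) show that $\o(\nu,\lambda)=\o(\nu,0)\in\cD$ for all small real $\lambda$. By Fubini's theorem, the Borel set of $c\in(0,\infty)^d$ in the ball with $\o(c)\in\cD$ has positive measure. Proposition \ref{freq}(4) concludes the proof.
\end{proof}

To prove Lemma \ref{climb} we need directions that satisfy the first hypothesis of Proposition \ref{curve}.

\begin{Lem}\label{dir}
Let $\o^*\in\cD$, let $\Gamma\subset\R^J$ be a nonempty open cone, and let $b:\Gamma\to\R^{J^c}$ be smooth and positively homogeneous of degree $1$. There are $v\in\Z^J$ and $a\in\Z$ such that $w=v+a\o^*_J\in\Gamma$ and
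\[
\sp{l,b(w)-a\o^*_{J^c}}\notin\Z\qquad\text{for }l\in\Z^{J^c},\ 0<|l|\le2.
\]
\end{Lem}

\begin{proof}
Fix $v_0\in\Gamma\cap\Z^J$. For $l\ne0$ consider the $\Q$-linear map
\[
\Q^J\times\Q\ni(e,a)\mapsto\sp{l,Db(v_0)(e+a\o^*_J)-a\o^*_{J^c}}\in\R/\Q.
\]
If it were zero, $p=Db(v_0)^Tl$ would be rational, and so would $\sp{p,\o^*_J}-\sp{l,\o^*_{J^c}}$. This contradicts $\o^*\in\cD$. So some integer $(e,a)$ avoids the finitely many kernels with $0<|l|\le2$. For $v=nv_0+e$,
\[
b(w)=nb(v_0)+Db(v_0)(e+a\o_J^*)+O(1/n).
\]
Let $n\to\infty$ along a sequence for which $nb(v_0)\to0$ mod $\Z^{J^c}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{climb}]
We use the following consequence of Taylor's formula. Let a smooth function of $\zeta\in\C$ and of parameters have, at $\zeta=0$, an expansion free of $\bar\zeta$ and divisible by $\zeta^q$. Then its quotient by $\zeta^q$ is smooth.

(a) Let $m=|J|\ge1$. Apply Lemma \ref{dir} to $b(w)=Bw$ in $m$ narrow cones. We get pairs $(v_i,a_i)$ for which the $w_i=v_i+a_i\o_J^*$ form a basis. Let $c(\zeta)$ have coordinates $(\zeta w_i,0)$. Then $F=\o\circ c$ has the form required in Proposition \ref{curve}, with $q=1$ and $h(0)=Bw_i-a_i\Omega^*$. If $F(\zeta)$ is $J$-good, Proposition \ref{freq}(1) and the invertibility of $\pa\o_J/\pa c_J$ give $\bar\pa c(\zeta)=0$, hence $\bar\pa F(\zeta)=0$. So $c(x)$ is admissible for a set of $x>0$ of density one at $0$.

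The condition on $h(0)$ is open. The same $(v_i,a_i)$ can therefore be used at every admissible point of type $J$ near $c^*$. Put $\o^0=\o^*_J$ and $\o^i=\o^{i-1}+x_i(v_i+a_i\o^{i-1})$, and parametrize $\R^J$ near $c^*$ by $\o_J$. By induction and Fubini's theorem, the $(x_1,\dots,x_m)$ in any small cube for which $\o^1,\dots,\o^m$ all correspond to admissible points have positive measure. The map $(x_1,\dots,x_m)\mapsto\o^m$ has partial derivatives $w_i$ at $0$. It is a local diffeomorphism, and (a) follows.

(b) Let $G_p$ be the lowest nonzero homogeneous part of $G$, of degree $p\ge2$, and let $q=p-1$. Let $I\subset J^c$ be minimal among the supports of its monomials. Every monomial of $G_p|_{\C^I}$ has support $I$. If $\lambda^\alpha$ is the lexicographically leading one, the coefficient of $\lambda^{|I|\alpha}$ in $\det(\lambda_i\lambda_j\pa_i\pa_jG_p)_{i,j\in I}$ is a nonzero multiple of
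\[
\det(\alpha_i\alpha_j-\delta_{ij}\alpha_i)=\pm(p-1)\prod_{i\in I}\alpha_i\ne0.
\]
So the Hessian of $G_p|_{\C^I}$ is invertible at some $A_0\in(0,\infty)^I$. Put $J'=J\cup I$.

By \eqref{taylor}, for $w_J\in\R^J$ and $A\in\C^I$,
\begin{equation}\label{blow}
\zeta^{-q}\big(\Omega(\zeta^qw_J,\zeta A)-\Omega^*\big)=Bw_J+\nabla G_p(A)+O(\zeta),
\end{equation}
and the left side is smooth across $\zeta=0$. The map
\[
(w_J,A)\mapsto w=\big(w_J,(Bw_J+\nabla G_p(A))_I\big)\in\R^{J'}
\]
is a local diffeomorphism at $(0,A_0)$, where its value is nonzero by Euler's identity. It sends $(s^qw_J,sA)$ to $s^qw$. So it has a smooth inverse on an open cone $\Gamma$, with $A=A_w\in(0,\infty)^I$ and invertible Hessian at $A_w$. The components of $Bw_J+\nabla G_p(A_w)$ outside $J'$ define a map $b(w)$, homogeneous of degree $1$. Choose $w=v+a\o^*_{J'}\in\Gamma$ by Lemma \ref{dir}, applied with $J'$.

The implicit function theorem gives a smooth $A(\zeta)$, real for real $\zeta$, with $A(0)=A_w$, for which the $I$-components of \eqref{blow} equal $w_I$. Let $c(\zeta)\in\C^{J'}$ have coordinates $(\zeta^qw_J,\zeta A(\zeta))$, and put $F=\o\circ c$. Then $F_{J'}=\o^*_{J'}+\zeta^qw$. So $F$ has the form required in Proposition \ref{curve} for $J'$, with $h(0)=b(w)-a\o^*_{J'^c}$.

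At $c(\zeta)$, the real differential of $\Omega_I$ in $\lambda_I$ is $\zeta^{q-1}(\operatorname{Hess}_IG_p(A_w)+O(\zeta))$. Hence $\o_{J'}|_{\C^{J'}}$ has invertible differential at $c(\zeta)$ for small $\zeta\ne0$. As in (a), this gives the second hypothesis of Proposition \ref{curve}. Thus $F(x)\in\cD$ for arbitrarily small $x>0$, and these $c(x)$ are admissible of type $J'$.
\end{proof}

\section{Proof of Proposition \ref{curve}}\label{scurve}

Put $\hat F=(F,1)$ and $\hat\o=(\o^*,1)$. For nonzero $m=(k,m_{d+1})\in\Z^{d+1}$ let $D_m=\sp{m,\hat F}$. Fix $\gamma,\tau$ with $|\sp{m,\hat\o}|\ge\gamma|m|^{-\tau}$. Only the $m$ with $|m|\le C|k|$ matter, since $|D_m|\ge1$ otherwise. We work on an interval $[0,\delta_0]$, with $\delta_0$ small, and use three elementary facts.

\smallskip
\noindent (F1) \emph{If $\|f\|_{C^{n+1}}\le C$, $n\ge1$, and $0<\beta\le1$, then}
\[
\Leb\{|f|\le\e,\ \max_{j\le n}|f^{(j)}|\ge\beta\}\le C\beta^{-2}\e^{1/n}.
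\]
We may assume $\e<\beta$. Cut $[0,\delta_0]$ into $C/\beta$ intervals so that, on each one that meets the set, some $|f^{(j)}|$ with $1\le j\le n$ stays above $\beta/2$. There the classical sublevel estimate \cite{P} gives measure at most $C(\e/\beta)^{1/j}$.

\smallskip
\noindent (F2) \emph{Let $Y$ be Lipschitz with $Y(0)=\hat\o$. Suppose that, for some $p$ and all $m$ in a given set, $\Leb\{|\sp{m,Y}|\le\e\}\le C(|m|^\tau\e)^{1/p}$ for all $\e>0$. For $\tau_1$ large, the closed set $E$ where $|\sp{m,Y}|\ge\frac\gamma2|m|^{-\tau_1}$ for all these $m$ contains $0$, and $\Leb([0,\delta]\setminus E)=O(\delta^2)$.}

Indeed, on $[0,\delta]$ the inequality can fail only if $|m|\ge C^{-1}\delta^{-1/(\tau+1)}$, and we sum over such $m$.

\smallskip
\noindent (F3) \emph{Given $C$ and $\tau'$, for $\zeta$ small enough and every $m$ with $k\neq0$, the bound $|D_m(\zeta)|\ge C^{-1}|m|^{-\tau'}$ implies $|D_m(\zeta)|>\vt_k$.}

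This is clear for large $k$. The finitely many other inequalities are strict at $\zeta=0$.

\medskip
\noindent\textbf{Step 1: the Melnikov divisors.} Let $k\in\cK_J$. Put $u=\zeta^q$, $l=k_{J^c}$ and $n=\sp{k_J,v}-am_{d+1}\in\Z$. Then
\[
\frac{D_m(\zeta)}{1+au}=\sp{m,\hat\o}+g(\zeta),\qquad g=\frac{u}{1+au}\big(n+\sp{l,h(\zeta)}\big).
\]
If $(n,l)=0$, then $|D_m|\ge\frac\gamma2|m|^{-\tau}$. Otherwise hypothesis (1) gives $|\re(n+\sp{l,h})|\ge C^{-1}$ near $0$, uniformly in $m$. This has two consequences.

First, $|g'(x)|\ge C^{-1}x^{q-1}$ for real $x>0$, so $\Leb\{|D_m|\le\e\}\le C\e^{1/q}$. Thus (F2) applies to $Y=\hat F$ and to all $m$ with $k\in\cK_J$. Let $E$ and $\tau_1$ be the resulting set and exponent.

Second, let $\zeta=x+iy$ with $0<y<x/(2q)$. Then $\im\frac u{1+au}\ge C^{-1}|\zeta|^{q-1}y$, whereas $|u|\,|\im\sp{l,h}|\le C|\zeta|^qy$. Since $\sp{m,\hat\o}$ is real,
\begin{equation}\label{imag}
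|D_m(\zeta)|\ge C^{-1}|\im g(\zeta)|\ge C^{-1}y^q.
\end{equation}

\medskip
\noindent\textbf{Step 2: a domain of holomorphy.} Let
\[
\cU=\{x+iy:\ 0<x<\delta_0,\ \operatorname{dist}(x,E)<4qy<2x\}.
\]
This is a Lipschitz Jordan domain, and $E\subset\pa\cU$. Each $\zeta\in\cU$ is within $Cy$ of $E$. For $k\in\cK_J$ we therefore have $|D_m(\zeta)|\ge\frac\gamma2|m|^{-\tau_1}-C|m|y$. Together with \eqref{imag}, this gives
\[
|D_m(\zeta)|\ge C^{-1}|m|^{-q(\tau_1+1)}.
\]
The constants do not depend on $\delta_0$. By (F3), for $\delta_0$ small, $F$ is $J$-good throughout $\cU$. By hypothesis (2) it is holomorphic there.

\medskip
\noindent\textbf{Step 3: a Wronskian.} Let $V\subset\R^{d+1}$ be the linear span of $\hat F(E)$, with an orthonormal basis $(e_i)$. It contains $\hat\o$. Let $W$ be the Wronskian, with respect to $x$, of the functions $\sp{e_i,\hat F}$. It is continuous on $\overline\cU$ and holomorphic in $\cU$. It is not identically zero in $\cU$. Otherwise these functions would be linearly dependent on $\cU$, hence on $E$, contrary to the definition of $V$.

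Let $\mathfrak h$ be the harmonic measure of $\cU$ at a point where $W\ne0$. Since $\log|W|$ is subharmonic and bounded above, $\mathfrak h\{|W|\le e^{-T}\}\le C/T$ for $T\ge1$. Lavrentiev's theorem (see \cite{JK}) states that in a chord-arc domain, such as $\cU$, there are $C,\eta>0$ with $\operatorname{length}(Z)\le C\mathfrak h(Z)^\eta$ for all Borel $Z\subset\pa\cU$. Taking $T=\delta^{-2/\eta}$, we get
\begin{equation}\label{wr}
\Leb\{x\in E:|W(x)|\le e^{-T}\}=O(\delta^2).
\end{equation}

\medskip
\noindent\textbf{Step 4: resonances of high order.} Now let $m\neq0$ be arbitrary, and let $m'$ be its orthogonal projection on $V$. Since $\hat\o\in V$, we have $|m'|\ge C^{-1}|m|^{-\tau}$. On $E$ we have $D_m=|m'|f$, where $f=\sp{m'/|m'|,\hat F}$. Where $|W|\ge e^{-T}$, we have $\max_{j\le d}|f^{(j)}|\ge C^{-1}e^{-T}$. By (F1),
\[
\Leb\{x\in E:|W|\ge e^{-T},\ |D_m|\le e^{-3dT}|m|^{-\tau_2}\}\le Ce^{-T}|m|^{(\tau-\tau_2)/d}.
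\]
Take $\tau_2$ large, sum over $m$, and use \eqref{wr}. For all $x\in[0,\delta]$ outside a set of measure $O(\delta^2)$,
\[
|D_m(x)|>e^{-3dT}|m|^{-\tau_2}\qquad\text{for all }m\ne0.
\]
For these $x$, $F(x)$ is Diophantine mod $1$. Also $|D_m(x)|>\vt_k$ whenever $|k|\ge T^3$, if $\delta$ is small.

\medskip
\noindent\textbf{Step 5: resonances of low order.} Let $V_0\ni\hat\o$ be the span of the derivatives of all orders of $\hat F|_\R$ at $0$. Let $Y$ be the orthogonal projection of $\hat F|_\R$ on $V_0$. Finitely many derivatives, of order at most $p$, span $V_0$. So for every unit $e\in V_0$ we have $\max_{j\le p}|\sp{e,Y^{(j)}}|\ge C^{-1}$ near $0$. By (F1), fact (F2) applies to $Y$ and all $m\ne0$, with some exponent $\tau_3$.

The difference $\hat F-Y$ is flat at $0$, and $T^3$ is a fixed power of $1/\delta$. So for small $\delta$, outside a subset of $[0,\delta]$ of measure $O(\delta^2)$, we have $|D_m(x)|\ge\frac\gamma4|m|^{-\tau_3}$ for all $|m|\le CT^3$. By (F3), $|D_m(x)|>\vt_k$ for $0<|k|<T^3$. With Step 4, this gives $F(x)\in\cD$. \qed

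\section{Proof of Proposition \ref{freq}}

\subsection{The formal counter-term}
Use the coordinates $\xi,\eta=(x\pm iy)/\sqrt2$, in which $r_j=\xi_j\eta_j$. Put $H_\mu=\sp{\mu,r}+P$. Call $\mu\in\C^d$ non-resonant if $\sp{k,\mu}\notin\Z$ for all $k\ne0$. For such $\mu$, $H_\mu$ has a Birkhoff normal form $\cN(r;\mu)=\sp{\mu,r}+O(r^2)$. Its coefficients are meromorphic in $\mu$ and regular at non-resonant points. Define the formal series
\begin{equation}\label{defM}
M(c,\o)=\o+\sum_{\alpha\ne0}M_\alpha(\o)c^\alpha\qquad\text{by}\qquad\pa_r\cN(c;M(c,\o))=\o.
\end{equation}
Differentiating in $c$ and in $\o$ gives $(\pa_\o M)^{-1}\pa_cM=-\pa_r^2\cN$. Hence
\begin{equation}\label{sym}
\pa_cM\,(\pa_\o M)^T\quad\text{is symmetric.}
\end{equation}
We must estimate $M_\alpha$, for $\alpha$ supported in $J$, using only the divisors indexed by $\cK_J$.

Fix $J$. Consider formal series in $\xi,\eta$ and $c\in\C^J$, with coefficients continuous in $t\in\T$. Give $\xi_j,\eta_j$ degree $1$ and $c_j$ degree $2$. Let $\fm^N$ be the set of series whose terms have degree at least $N$. Put $\rho=r-c$ and $z^k=\prod\xi_j^{k_j^+}\eta_j^{k_j^-}$ for $k\in\Z^d$. The monomials $z^kc^\alpha\rho^\beta$ form a basis. Define the \emph{order} of such a monomial to be $|k_{J^c}|+2|\beta|$, and let $\fa_p$ be the set of series whose terms have order at least $p$. Since the $\rho_j$ commute with each other and $\{z^k,\rho_j\}=-ik_jz^k$, Leibniz's rule gives
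\[
\{\fa_p,\fa_{p'}\}\subset\fa_{p+p'-2},\qquad\{\fm^N,\fm^{N'}\}\subset\fm^{N+N'-2}.
\]
A monomial of order at most $2$ has $k\in\cK_J\cup\{0\}$.

Let $[\cdot]$ denote the time average of the terms with $k=0$. The operator $L=\pa_t+\{\cdot,\sp{\o,r}\}$ acts on the coefficient of a monomial as $\pa_t-i\sp{k,\o}$. For $k\ne0$ its inverse has sup norm at most $C/\min(1,\|\sp{k,\o}\|)$. For $k=0$ it has a bounded inverse on functions of mean zero.

Let $\phi^s$ be the flow of $\chi(t,\cdot)$, with $t$ frozen. The change of variables $\phi^1$ transforms the Hamiltonian $\sp{\o,r}+R$ into $\sp{\o,r}+R'$, where
\begin{equation}\label{lie}
R'=R\circ\phi^1-\int_0^1(L\chi)\circ\phi^s\,ds.
\end{equation}

\subsection{The iteration}
Put $N_n=2^n+2$ and $\beta_n=\frac12-2^{-n-2}$. Let $s_0=1$ and $s_{n+1}=s_n\exp(-2N_n^{-1/4})$, so that $s_n\to s_\infty>0$. Define
\begin{align*}
D(s)&=\{|\xi_j|,|\eta_j|<s,\ |c_j|<s^2\},\\
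\cW_n&=\{\o\in\C^d:\|\sp{k,\o}\|>\beta_n\vt_k\ \text{ for }k\in\cK_J,\ |k|<N_n\}.
\end{align*}
After a dilation of $z$, we may assume that $|P|\le\e$ on $D(1)$, with $\e$ as small as we wish.

\begin{Lem}\label{kam}
There are $\mu_n(c,\o)$, $\Phi_n(t,z,c,\o)$ and $R_n(t,z,c,\o)$, continuous in $t$ and holomorphic on $D(s_n)\times\cW_n$, such that:
\begin{enumerate}
\item $\Phi_n$ is symplectic in $z$ and transforms $H_{\mu_n}$ into $\sp{\o,r}+R_n$;
\item $R_n\in\fm^3$ and $R_n\in\C[[c]]+\fa_3+\fm^{N_n}$;
\item $\mu_n-\o$ and $\Phi_n-z$ belong to $\fm^2$; they and $R_n$ are bounded by $C\e$;
\item $(\mu_{n+1},\Phi_{n+1},R_{n+1})\equiv(\mu_n,\Phi_n,R_n)$ mod $\fm^{N_n-2}$.
\end{enumerate}
They are real for real arguments, and independent of $t$ if $P$ is.
\end{Lem}

\begin{proof}
Start with $\mu_0=\o$, $\Phi_0=z$, $R_0=P$. At step $n$ write $N=N_n$, $R=R_n$ and $\e_n=\sup|R|\le1$; note that $N_{n+1}=2N-2$. Let $\o$ satisfy $\|\sp{k,\o}\|>\beta_n\vt_k$ for all $k\in\cK_J$ with $|k|<N_{n+1}$.

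Let $\pi$ be the projection on the monomials of order at most $2$ and degree in $[N,2N-2)$. Let $Q$ be the part of $R$ of order at least $3$ and degree less than $N$. We solve
\[
L\chi=(1-[\cdot])\,\pi\big(R+\{Q,\chi\}\big),\qquad\chi=\pi\chi,\quad[\chi]=0.
\]
The operator $\chi\mapsto L^{-1}(1-[\cdot])\pi\{Q,\chi\}$ raises the order, so its cube is zero. Thus there is a unique solution, given by a Neumann series with three terms. Write $[\pi(R+\{Q,\chi\})]=e(c,\o)+\sp{v(c,\o),r}$, where $v\in\fm^{N-2}$. By \eqref{lie}, $R'\equiv R-L\chi+\{Q,\chi\}$ mod $\fm^{2N-2}$. Hence
\[
R'-\sp{v,r}\in\C[[c]]+\fa_3+\fm^{2N-2}.
\]

We turn to the estimates. For polynomials of degree less than $4N$, the sup norm on $D(s)$ is comparable, within a factor $N^C$, to the largest sup norm of a term in the ordinary monomial basis. The part of order at most $2$ of such a term $z^k(c+\rho)^\beta c^\alpha$ is found by expanding to first order in $\rho$. So truncations, the projections above and derivatives all have norm at most $N^C$. Each application of $L^{-1}$ costs at most $Ce^{C\sqrt N}$. Finally, terms of degree at least $N$ gain a factor $e^{-N^{3/4}}$ when $s_n$ is replaced by $s_n'=s_n\exp(-N^{-1/4})$. Therefore, on $D(s_n')$,
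\[
|\chi|+|\pa_z\chi|+|L\chi|+|v|\le a_n\e_n,\qquad a_n=C\exp(C\sqrt N-N^{3/4}).
\]

Put $\varrho_n=2^{-n-3}\kappa e^{-\sqrt{2N}}/(2N)$. For $\o'\in\cW_{n+1}$, the polydisc of radius $\varrho_n$ about $\o'$ consists of frequencies $\o$ allowed above. The sequences $a_n/\varrho_n$ and $a_n/(s_n'-s_{n+1})$ are bounded. So if $\e_n$ is below a constant independent of $n$, then $\phi^s$ maps $D(s_{n+1})$ into $D(s_n')$ for $0\le s\le1$. Moreover, by the contraction principle, $\o+v(c,\o)=\o'$ has a holomorphic solution $\o=\o(c,\o')$, with $\o-\o'\in\fm^{N-2}$ and $|\o-\o'|\le a_n\e_n$.

Define $\mu_{n+1},\Phi_{n+1},R_{n+1}$ at $\o'$ to be $\mu_n$, $\Phi_n\circ\phi^1$ and $R'-\sp{v,r}$ at $\o(c,\o')$. Then (1), (2) and (4) hold. We have $\e_{n+1}\le(1+Ca_n)\e_n$, and the bounds for $\mu_n-\o$ and $\Phi_n-z$ grow by at most $Ca_n\e_n$. Since $\sum a_n<\infty$, the induction closes for small $\e$ and gives (3). The last assertion follows from the uniqueness of $\chi$.
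\end{proof}

We claim that, for non-resonant $\o\in\cW_n$ and $c\in\C^J$,
\begin{equation}\label{ident}
\mu_n(c,\o)\equiv M(c,\o)\mod\fm^{N_n-2}.
\end{equation}
Birkhoff's theorem applies without change to series in $\sp{\o,r}+\fm^3$, since the $c_j$ Poisson commute with everything. Such a series is transformed, by generators in $\fm^3$, into a unique time-independent series in $(r,c)$. For $H_{\mu_n}$ this normal form is $\cN(r;\mu_n)$. By Lemma \ref{kam}(2), the equivalent Hamiltonian $\sp{\o,r}+R_n$ can be normalized below degree $N_n$ by generators in $\fa_3$. It follows that
\[
\cN(r;\mu_n)\in\sp{\o,r}+\C[[c]]+\fa_3+\fm^{N_n}.
\]
A series in $(r,c)$ that lies in $\fa_3$ vanishes to second order on $r=c$. So $\pa_r\cN(c;\mu_n)\equiv\o$ mod $\fm^{N_n-2}$, and \eqref{ident} follows from \eqref{defM}.

\subsection{Smooth extension}
By Lemma \ref{kam}, a Taylor coefficient of degree $p$ of $\mu_n-\o$ or $\Phi_n-z$ does not depend on $n$ once $2^n>p$. It is holomorphic and bounded by $C^p$ on the set
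\[
\{\o:\|\sp{k,\o}\|>\tfrac12\vt_k\ \text{ for }k\in\cK_J,\ |k|\le2p+2\}.
\]
By \eqref{ident}, this applies to $M_\alpha$, with $J=\operatorname{supp}\alpha$ and $p=2|\alpha|$.

Let $b_{J,p}(\o)$ be the product, over these $k$, of standard cut-off functions equal to $0$ when $\|\sp{k,\o}\|\le\frac34\vt_k$ and to $1$ when $\|\sp{k,\o}\|\ge\vt_k$. We choose them invariant under conjugation. By Cauchy's estimates, the product of $b_{J,p}$ with the coefficient has $C^j$ norm at most $C_je^{C_j\sqrt p}C^p$. Hence
\[
\tilde M(c,\o)=\o+\sum_{\alpha\ne0}b_{\operatorname{supp}\alpha,\,2|\alpha|}(\o)M_\alpha(\o)c^\alpha
\]
converges with all its derivatives for $c$ in a fixed polydisc. It is smooth, and holomorphic in $c$. In the same way, with $J=\{1,\dots,d\}$ and $t=0$, the stable coefficients of $\Phi_n$ give a smooth map $\tilde\Phi(z,c,\o)=z+O(|z|^2+|c|)$. Using the implicit function theorem, define
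\[
\tilde M(c,\o(c))=\o_0,\qquad\Psi(z)=\tilde\Phi\big(z,r(z),\o(r(z))\big).
\]
Then $D\Psi(0)$ is the identity. We check the four properties.

(1) If $\operatorname{supp}\alpha\subset J$, then $\cK_{\operatorname{supp}\alpha}\subset\cK_J$. So each coefficient of $\tilde M|_{c\in\C^J}$ is holomorphic near a $J$-good $\o$. Thus $\bar\pa_\o\tilde M=0$ at $(c,\o(c))$. Now differentiate the equation defining $\o(c)$.

(2) Near a good $\o^*$, each coefficient of $\tilde M$ equals that of $M$. So $\bar\pa_\o\tilde M$ is flat along $\{\o=\o^*\}$. By \eqref{sym}, so is the antisymmetric part of $\pa_c\tilde M(\pa_\o\tilde M)^T$. Hence, up to flat terms, $\bar\pa\o=0$ and $\pa_c\o=-(\pa_\o\tilde M)^{-1}\pa_c\tilde M$ is symmetric.

(3) The map $g(c)=\tilde M(c,\o^*)-\o_0$ is real analytic, and its zero set is $\{\o(c)=\o^*\}$. The matrix $\pa g/\pa c_J=-\pa_\o\tilde M\,\pa\o/\pa c_J$ is injective at $c^*$. So $|J|$ suitable components of $g$ vanish exactly on an analytic graph $c_J=\psi(c_{J^c})$. By hypothesis, $g$ is flat at $c^*$ on the smooth graph $\{\o_J=\o_J^*\}$. The two graphs therefore have the same Taylor series. So $g$ is flat on the analytic graph, and vanishes on it. Thus $\o=\o^*$ on that graph, and the two graphs coincide.

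(4) Take $J=\{1,\dots,d\}$ and a real good $\o$. The sequences $\mu_n,\Phi_n,R_n$ are bounded and their coefficients stabilize. So they converge uniformly on $D(s_\infty/2)$, to $\tilde M$, to a symplectic map $\Phi$ with $\Phi|_{t=0}=\tilde\Phi$, and to some $R\in\C[[c]]+\fa_3$. Passing to the limit in the flows, $\Phi$ conjugates the flow of $\sp{\o,r}+R$ to that of $H_{\tilde M(c,\o)}$. The vector field of $R$ vanishes on $\{r=c\}$. For $\o=\o(c)$ we have $H_{\tilde M}=H$, and (4) follows. \qed

\section{Proof for analytic invariant tori}

Write the first six coordinates of $\o_0$ as $(\o_1,\o_2,\o_3,\alpha,\beta_1,\beta_2)$. We may assume $\o_1\ne0$. Put $\varpi(s)=(\o_1,\o_2+s,\o_3+s^2)$, and denote points of $\T^4$ by $(\theta,x)\in\T^3\times\T$.

\begin{Prop}\label{cob}
There is a family $X_s$ of real analytic vector fields on $\T^4$, polynomial in $s$, with $\dot\theta=\varpi(s)$ and $X_0=(\o_1,\o_2,\o_3,\alpha)$, that has the following property. For every real function $b$ of Gevrey order $1+\frac1{40}$ supported in $[-2,2]$, there are real functions $g_b,h_b$ on $\T^4\times\R$ with
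\[
g_b(\cdot,s)=b(s)+X_sh_b(\cdot,s)\qquad\text{for all }s\in\R.
\]
In $(\theta,x)$ they are holomorphic on a complex neighborhood of $\T^4$ independent of $b$. On it $h_b$ is bounded, and $g_b$ is affine in $s$ with bounded coefficients.
\end{Prop}

\begin{proof}[Proof that Proposition \ref{cob} implies Theorem \ref{C}]
For $n\ge0$ let $I_n=\{2^{-n-1}\le|s|\le2^{-n}\}$. Choose $b_n$ as in the proposition, with $sb_n(s)=1$ on $I_n$ and $b_n=0$ on $I_m$ for $|m-n|\ge2$. For $i=1,2$ put
\[
g_i=\sum_{n\equiv i\ (2)}\e_ng_{b_n},\qquad h_i=\sum_{n\equiv i\ (2)}\e_nh_{b_n}.
\]
Here the $\e_n$ are so small that the sums converge in the complex neighborhood, and are such that $(\beta_i+\e_n)/\o_1\in\Q$. On $\T^6\ni q=(\theta,x,\varphi_1,\varphi_2)$ consider
\[
Y_s=X_s+\sum_{i=1,2}(\beta_i+sg_i)\,\pa_{\varphi_i}.
\]
If $s\in I_n$ and $i\equiv n$ mod $2$, then $\varphi_i-sh_i$ has constant derivative $\beta_i+\e_n$ along $Y_s$. So for suitable integers $m\ne0$ and $m'$, the function $m(\varphi_i-sh_i)-m'\theta_1$ mod $2\pi$ is a continuous first integral.

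Fix such an $s$ and an orbit $q(t)$. Let $\nu$ be a limit of its time averages. It is carried by a level set of the first integral, so it is not invariant under all translations of $\varphi_i$. Hence $\int\pa_{\varphi_i}e\,d\nu\ne0$ for some real trigonometric monomial $e$.

Let $G(q)$ be the real analytic function whose sine and cosine coefficients of index $k$ are independent and uniformly distributed in $[0,e^{-|k|}]$. Given the other coefficients, the integral $\int_0^T\pa_{\varphi_i}G(q(t))\,dt$ is bounded in $T>0$ for at most one value of the coefficient of $e$. So it is almost surely unbounded. By Fubini's theorem we can fix $G$ for which it is unbounded for almost every $(q(0),s)$ with $|s|<1$.

On $\T^6\times\R^6$ put $K_s(q,r)=\sp{Y_s(q),r}+s^2G(q)$. Under $K_s$ we have $\dot q=Y_s$, and the action conjugate to $\varphi_i$ has derivative $-s^2\pa_{\varphi_i}G$. So almost all orbits are unbounded, for almost every $|s|<1$. For $d\ge7$ take
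\[
H=K_{r_d}+\sum_{j\ge7}\o_{0,j}r_j,
\]
for which $r_d$ is conserved. For $d=6$ define $H$ near $r=0$ by the implicit equation $K_H(q,r)=H$. It is a submersion in $r$, and on $\{H=s\}$ its vector field is that of $K_s$ divided by $1-\pa_sK_s$. In both cases $H=\sp{\o_0,r}+O(|r|^2)$, and the theorem follows.
\end{proof}

To prove Proposition \ref{cob} we select a set of complex resonances. Let $K_n=2^n$ and $y_n=K_n^{-1/20}$, for $n\ge n_0$ with $n_0$ large. Let $\Sigma_n$ be the set of $p\in\C$ with $|p|\le4$ and $\im p\ge y_n/2$ that solve
\[
\sp{k,\varpi(p)}=\alpha\qquad\text{for some }k=k_p\in\Z^3\text{ with }k_3=K_n\text{ and }k_2\text{ odd}.
\]
Put $\Sigma=\bigcup\Sigma_n$. For $p\in\Sigma_n$ we have $\sp{k_p,\varpi(s)}-\alpha=K_n(s-p)(s-\bar p)$. Thus $|k_p|\le CK_n$, and
\[
\re p=-\frac{k_2}{2K_n},\qquad|p|^2=\frac{\sp{k_p,\varpi(0)}-\alpha}{K_n}.
\]
So $\Sigma_n$ lies on vertical lines at distance $1/K_n$ from each other, and on each line $|p|^2$ runs through a progression of step $|\o_1|/K_n$. Different $n$ give different lines. We obtain two properties.
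\begin{itemize}
\item Distinct points of $\bigcup_{m\le n}\Sigma_m$ are at distance at least $(CK_n)^{-1}$.
\item If $|w|\le3$ and $\im w\ge y_n$, the disc about $w$ of radius $\rho_n=C(K_ny_n)^{-1/2}=CK_n^{-19/40}$ contains at least $K_n$ points of $\Sigma_n$.
\end{itemize}

\begin{Lem}\label{wolff}
For $b$ as in Proposition \ref{cob}, there are $c_p\in\C$ with $\sum|c_p|e^{A|k_p|}<\infty$ for every $A$, such that $b(s)=\re\sum_{p\in\Sigma}c_p/(s-p)$ for all $s\in\R$.
\end{Lem}

\begin{Lem}\label{time}
There is a family $X_s$ as in the first sentence of Proposition \ref{cob}, of degree $2$ in $s$, with the following property. For each $p\in\Sigma$ there is a function $f_p$, holomorphic and bounded by $e^{C|k_p|}$ on a fixed complex neighborhood of $\T^4$, such that $X_pf_p=1$.
\end{Lem}

\begin{proof}[Proof of Proposition \ref{cob}]
For real arguments put
\[
h_b=-\re\sum_p\frac{c_pf_p}{s-p},\qquad g_b=-\re\sum_pc_p\,\frac{X_s-X_p}{s-p}f_p.
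\]
The second sum is affine in $s$. Since $(X_s-X_p)f_p=X_sf_p-1$, we have $g_b=b+X_sh_b$. The bounds follow from the two lemmas.
\end{proof}

\begin{proof}[Proof of Lemma \ref{wolff}]
By \cite{D}, $b$ has a $C^1$ extension $\tilde b$, supported in $|w|\le5/2$, with $|\bar\pa\tilde b(w)|\le C\exp(-C^{-1}|\im w|^{-40})$. Apply the Cauchy--Pompeiu formula and reflect the lower half-plane. This gives
\[
b(s)=\re\int\frac{d\mu(w)}{s-w},
\]
where $\mu$ is a complex measure on the upper half-plane whose density obeys the same bound. Let $\mu_{n_0}$ be its restriction to $\{\im w>2y_{n_0}\}$. For $n>n_0$ let $\mu_n$ be its restriction to $\{2y_n<\im w\le2y_{n-1}\}$. The mass of $\mu_n$ is at most $C\exp(-C^{-1}K_n^2)$.

Let $K=K_n$, $|w|\le3$ and $\im w\ge y_n$. Let $p_1,\dots,p_K$ be the $K$ points of $\Sigma_n$ nearest to $w$, with ties broken in a fixed order. With $\Pi(s)=\prod(s-p_j)$,
\[
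\frac1{s-w}=\sum_j\frac{L_j(w)}{s-p_j}+\frac{\Pi(w)}{\Pi(s)(s-w)},\qquad L_j(w)=\prod_{l\ne j}\frac{w-p_l}{p_j-p_l}.
\]
By separation, the $i$-th nearest neighbor of $p_j$ is at distance at least $\sqrt i/(CK)$. So $|L_j(w)|\le(C\rho_n\sqrt K)^K$, and $\sum_j|L_j(w)|\le K^{K/30}$. By Cauchy's formula, for real $s$ the last term equals $\int d\sigma(w')/(s-w')$, for a measure $\sigma$ on the circle $|w'-w|=K^{-1/10}$. The mass of $\sigma$ is at most $(2\rho_nK^{1/10})^K\le K^{-K/3}$.

At stage $n$, integrate this identity against the sum of $\mu_n$ and the measure left over from stage $n-1$. The total displacement from stage $n$ onward is $\sum_{j\ge n}K_j^{-1/10}\le\min(y_n,\frac12)$. So the identity is always applied where it is valid. The mass $m_n$ treated at stage $n$ satisfies
\[
m_{n+1}\le K_n^{-K_n/3}m_n+C\exp(-C^{-1}K_n^2).
\]
Hence $m_n\le CK_n^{-K_n/7}$, and the coefficients produced satisfy $\sum_{p\in\Sigma_n}|c_p|\le CK_n^{-K_n/10}$. The remainder is at most $m_n/y_n$ on $\R$, and tends to zero.
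\end{proof}

\begin{proof}[Proof of Lemma \ref{time}]
Let $a_p=\e e^{-2|k_p|}$, with $\e$ small, and $E_p^\pm=a_pe^{\pm i\sp{k_p,\theta}}$. On the strip $|\im\theta_j|<1$ we seek a matrix $B(\theta,s)$ with columns
\[
B_1(s)=\binom10+\sum_p\frac{E_p^-B_2(\bar p)}{s-\bar p},\qquad
B_2(s)=\binom01+\sum_p\frac{E_p^+B_1(p)}{s-p}.
\]
Evaluating at the points $p$ and $\bar p$ gives a linear system for the bounded family $(B_1(p),B_2(\bar p))_p$. Its operator has norm at most $\sum a_pe^{|k_p|}/\im p=O(\e)$. So there is a unique solution, within $O(\e)$ of the constant terms. It is the limit of the solutions obtained by setting all but finitely many $a_p$ to zero. By uniqueness, for real $\theta$ and $s$, the column $B_2$ is $\overline{B_1}$ with its entries exchanged.

Consider first finitely many poles. Near $p$ write
\[
B=C_p\begin{pmatrix}1&E_p^+/(s-p)\\0&1\end{pmatrix}.
\]
By the definition of $B_2$, the matrix $C_p$ is holomorphic at $s=p$. There is a similar lower triangular factorization at $\bar p$. So $\det B$ has no poles. It tends to $1$ at infinity, hence equals $1$. Put $\pa=\sp{\varpi(s),\pa_\theta}$ and
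\[
A=\Big(\pa B+B\operatorname{diag}(\tfrac{i\alpha}2,-\tfrac{i\alpha}2)\Big)B^{-1}.
\]
For $p\in\Sigma_n$, the factorization gives
\begin{equation}\label{tri}
AC_p=\pa C_p+C_p\begin{pmatrix}i\alpha/2&iK_n(s-\bar p)E_p^+\\0&-i\alpha/2\end{pmatrix}.
\end{equation}
So $A$ has no pole at $p$, and likewise none at $\bar p$. Since $A=O(s)$ at infinity, it is affine in $s$. For real arguments $B\in SU(1,1)$ and $A\in\mathfrak{su}(1,1)$.

Now let the number of poles tend to infinity. The matrices $B$ converge for real $s$, so the affine functions $A$ converge on a smaller strip. At $s=p$, the columns of $C_p$ are
\[
B_1(p)\qquad\text{and}\qquad\binom01+\sum_{p'\ne p}\frac{E_{p'}^+B_1(p')}{p-p'}-E_p^+\,\pa_sB_1(p).
\]
By separation they converge too, and are bounded by $C|k_p|$. Thus \eqref{tri} at $s=p$, and $\det C_p=1$, hold in the limit.

Let $X_s$ be the vector field induced by $\dot\theta=\varpi(s)$, $\dot v=Av$ on the variables $\theta$ and $e^{ix}=v_1/v_2$. It is real for real $s$, and has degree $2$ in $s$. At $s=p$, write $C_p=(C_{ij})$ and put
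\[
\eta=\frac{C_{22}e^{ix}-C_{12}}{C_{11}-C_{21}e^{ix}}.
\]
The denominator is close to $1$ for $|\im x|<1$. By \eqref{tri}, $X_p\eta=i\alpha\eta-2K_n(\im p)E_p^+$. Since $\sp{k_p,\varpi(p)}=\alpha$, the function
\[
f_p=-\frac{\eta\,e^{-i\sp{k_p,\theta}}}{2K_na_p\im p}
\]
satisfies $X_pf_p=1$ and the required bound. Finally, the projective action of $B(\theta,0)^{-1}$ is a real analytic change of the coordinate $x$, close to the identity and independent of $s$. In the new coordinate, $X_0=(\o_1,\o_2,\o_3,\alpha)$.
\end{proof}

\end{document}
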